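\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RG}{\mathrm{RG}}

\begin{document}
\title{Rank gradients of pro-$p$ completions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the rank gradient of the pro-$p$ completion of an infinite, finitely presented, residually-$p$ group is its first $L^2$-Betti number.
Thus, along chains which define the pro-$p$ topology, L\"uck's approximation theorem holds with coefficients $\F_p$ in degree 1, and it holds in all degrees for orientable $PD_n$-groups with $n\leq4$.
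The same method shows that the $p$-ranks of the class groups grow sublinearly in every infinite Hilbert $p$-class field tower.
We also answer two questions of Hillman and Kochloukova on pro-$p$ completions of $PD_n$-groups.
\end{abstract}

\maketitle

\section{Introduction}

The rank gradient of a finitely generated pro-$p$ group $P$ is
\[
\RG(P)=\inf_U\frac{d(U)-1}{[P:U]},
\]
where $U$ runs through the open subgroups of $P$ and $d(U)$ is the least number of topological generators of $U$.
Suppose that $P$ is infinite and is the pro-$p$ completion $\widehat{G}_p$ of a finitely generated group $G$.
Then
\[
\RG(\widehat{G}_p)=\lim_{j\to\infty}\frac{\beta_1(G_j;\F_p)}{[G:G_j]}
\]
for every chain $G_1\geq G_2\geq\dots$ of normal subgroups which defines the pro-$p$ topology of $G$.
This number is also called the $p$-gradient of $G$.
If $G$ is finitely presented and residually-$p$, then the corresponding limit with coefficients $\Q$ is the $L^2$-Betti number $\beta_1^{(2)}(G)$, by L\"uck's approximation theorem \cite{Lu94}.

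The homology of subgroups of large $p$-power index governs the structure of pro-$p$ completions of Poincar\'e duality groups.
Kochloukova and Zalesskii \cite{KZ} used it to divide the completions of orientable $PD_3$-groups into four types.
Hillman and Kochloukova \cite{HK} refined this division and considered higher dimensions.
The least understood of the four types has positive rank gradient.
The $L^2$-Betti numbers of a $PD_n$-group can often be computed geometrically, and so one would like to know whether they determine the growth of its homology modulo $p$.

For finitely presented groups this is the approximation problem in prime characteristic, discussed by Ershov and L\"uck \cite{EL} and in the survey \cite{Lu16}.
The inequality $\RG(\widehat{G}_p)\geq\beta_1^{(2)}(G)$ holds for all infinite, finitely generated, residually-$p$ groups \cite{EL}.
Equality was known in special classes, such as amenable groups \cite{LLS} and groups for which the theory of cost supplies a matching upper bound \cite{AN}.
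The closest general result known to us is due to Lackenby \cite{La}: if $G$ is finitely presented and $\RG(\widehat{G}_p)>0$, then a subgroup of $p$-power index maps onto a nonabelian free group.
This makes the numbers $\beta_1(G_j;\Q)$ unbounded, but does not make them grow linearly.

After collecting notation and three lemmas in Sections \ref{prelim} and \ref{aux}, we prove our main theorem in Sections \ref{schreier} and \ref{main}.

\medskip
{\bf Theorem A.} {\it Let $G$ be a finitely presented group, or more generally a group of type $FP_2$, and let $(G_j)$ be a chain which defines the pro-$p$ topology of $G$. Then
\[
\lim_{j\to\infty}\frac{\beta_1(G_j;\F_p)-\beta_1(G_j;\Q)}{[G:G_j]}=0.
\]
If $G$ is infinite and residually-$p$ then $\RG(\widehat{G}_p)=\beta_1^{(2)}(G)$.}

\medskip
In particular, the $p$-gradient is the same for all the primes $p$ for which $G$ is residually-$p$.
If $G$ is only residually finite then, for each $p$, some chain defining the profinite topology computes $\beta_1^{(2)}(G)$ with coefficients $\F_p$ (Corollary \ref{resfin}).
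The first assertion of Theorem A is false for finitely generated groups in general, and its analogue in degree 2 is false as well (see \S\ref{examples}).
We do not settle the approximation problem for arbitrary chains with trivial intersection.
In particular, the $p$-adic analytic towers of \cite{BLLS} and \cite{CE} are covered only when they define the pro-$p$ topology.

The new ingredient is a sharpening of Schreier's inequality which takes account of torsion in the abelianization.
It needs no hypothesis on the relations.

\medskip
{\bf Theorem B.} {\it Let $P$ be a finitely generated pro-$p$ group, let $k\geq1$, and let $t_k(P)$ be the number of nontrivial cyclic summands of order at most $p^k$ in $P/P'$. If $U$ is an open normal subgroup of $P$ contained in $P'P^{p^k}$ then
\[
\frac{d(U)-1}{[P:U]}\leq d(P)-1-\frac{t_k(P)}{p^k}.
\]}

Equality holds for free pro-$p$ products of copies of $\Z_p$ and $\Z/p^k\Z$.
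Bounds of this kind for groups with few generators go back to Taussky \cite{Ta} and Blackburn \cite{Bl}.
For instance, when $P/P'\cong(\Z/2\Z)^2$ we recover Taussky's theorem that $P'$ is procyclic.
The proof compares the dimensions of the spaces of characters of $P$ with values in two truncated polynomial rings.
It was suggested by the description of the Bockstein homomorphism as a Massey power \cite{Kr}, although Massey products do not appear in it.

In Section \ref{PD} we use duality to pass to all degrees.

\medskip
{\bf Theorem C.} {\it Let $n\leq4$, and let $X$ be a closed connected orientable $n$-manifold or the classifying space of an orientable $PD_n$-group. Suppose that $G=\pi_1(X)$ is residually-$p$. Let $(G_j)$ be a chain which defines the pro-$p$ topology of $G$, with associated covering spaces $X_j$. Then, for all $i$,
\[
\lim_{j\to\infty}\frac{\beta_i(X_j;\F_p)}{[G:G_j]}=\beta_i^{(2)}(\widetilde{X}).
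\]}

Thus if the group of a closed orientable aspherical 3-manifold is residually-$p$, then its completion is a pro-$p$ $PD_3$-group of rank gradient 0.

Section \ref{towers} concerns number fields.
Genus theory gives infinite towers of unramified $p$-extensions along which the $p$-rank of the class group grows linearly with the degree (see \cite{Ha} and \cite{HM}).
We show that this never happens along the Hilbert $p$-class field tower itself.

\medskip
{\bf Theorem D.} {\it Let $L=L_0\subset L_1\subset\dots$ be the Hilbert $p$-class field tower of a number field $L$, and suppose that it is infinite. Then, as $m\to\infty$,
\[
\frac{\dim_{\F_p}Cl(L_m)/pCl(L_m)}{[L_m:L]}=O\left(\frac1{\log m}\right).
\]}

Two problems are left open in \cite{HK} for orientable $PD_n$-groups $G$ with $n\geq4$.
The first is whether $\widehat{G}_p$ can be a pro-$p$ $PD_{n-1}$-group.
The second is whether $\widehat{G}_p$ can be an orientable pro-$p$ $PD_n$-group without $G$ being $p$-good.
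In the final Section \ref{examples} we show that both occur, for all $n\geq4$ and all $p$.
This follows from the next theorem, whose proof is elementary and independent of the rest of the paper.

\medskip
{\bf Theorem E.} {\it For every finitely presented group $Q$ there is an orientable $PD_4$-group $G=A\rtimes C$, where $A$ and $C$ are orientable surface groups of genus at least $2$, such that $\widehat{G}_p\cong\widehat{Q}_p\times\widehat{C}_p$ for all primes $p$.}

\section{Preliminaries}
\label{prelim}

Throughout, $p$ is a prime and $K$ is an algebraic closure of $\F_p$.
We write $\beta_i(-;F)$ for the dimension of $i$th homology with coefficients in a field $F$.
Subgroups of pro-$p$ groups are closed, and homomorphisms and cocycles defined on them are continuous.
Vector spaces over $K$ carry the discrete topology when they are used as coefficients.

Let $P$ be a finitely generated pro-$p$ group, with commutator subgroup $P'$, and let $P^q$ be the subgroup generated by the $q$th powers.
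The group $P/P'$ is a direct sum of $d(P)$ nontrivial procyclic groups.
Let $t(P)$ be the number of these which are finite, and $t_k(P)$ the number of order at most $p^k$.
If $T(P)$ is the torsion subgroup of $P/P'$ then
\begin{equation}
\label{large}
t(P)-t_k(P)\leq\frac{\log_p|T(P)|}{k}.
\end{equation}

Schreier's inequality states that $d(V)-1\leq[U:V](d(U)-1)$ for open subgroups $V\leq U$ of $P$.
Hence $(d(U)-1)/[P:U]$ does not increase as $U$ decreases.
It follows that $\RG(P)$ is the limit of these ratios over the directed set of open normal subgroups, and that
\begin{equation}
\label{mult}
\RG(U)=[P:U]\,\RG(P)
\end{equation}
for every open subgroup $U$.

A \emph{chain} in a finitely generated abstract group $G$ is a descending sequence of normal subgroups of finite index.
It \emph{defines the pro-$p$ topology} if all its terms have $p$-power index and every normal subgroup of $p$-power index contains one of them.
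Chains defining the profinite topology are defined similarly.
The open normal subgroups $U$ of $\widehat{G}_p$ are the closures of the images of the normal subgroups $H$ of $p$-power index in $G$.
We have $[\widehat{G}_p:U]=[G:H]$ and $U\cong\widehat{H}_p$.
Therefore $U/U'\cong\Z_p\otimes H/H'$, and so
\begin{equation}
\label{dictionary}
d(U)=\beta_1(H;\F_p),\qquad t(U)=\beta_1(H;\F_p)-\beta_1(H;\Q).
\end{equation}

We shall use L\"uck's theorem in the following form.

\begin{theorem}[\cite{Lu94}]
\label{luck}
Let $(G_j)$ be a chain in $G$ with trivial intersection, and let $C_*$ be a chain complex of finitely generated free $\Z G$-modules.
Then $\dim_\Q H_i(\Q\otimes_{\Z G_j}C_*)/[G:G_j]$ converges to the $i$th $L^2$-Betti number of $C_*$, for each $i$.
\end{theorem}

The next result is needed only for Corollary \ref{PD3}.
The deficiency of a finitely presented pro-$p$ group $U$ is $\mathrm{def}(U)=\beta_1(U;\F_p)-\beta_2(U;\F_p)$.

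\begin{theorem}[{\cite[Theorem B]{KZ}}; see also {\cite[Theorem A]{HK}}]
\label{four}
The pro-$p$ completion of an orientable $PD_3$-group is of exactly one of the following types:
(a) finite;
(b) an orientable pro-$p$ $PD_3$-group;
(c) a group having open subgroups of arbitrarily large deficiency;
(d) virtually $\Z_p$.
\end{theorem}

\section{Some auxiliary results}
\label{aux}

The first lemma is a well-known consequence of Hadamard's inequality.

\begin{lemma}
\label{hadamard}
Let $G$ be a group of type $FP_2$.
There is a constant $c\geq1$ such that the torsion subgroup of $H/H'$ has order at most $c^{[G:H]}$, for every subgroup $H$ of finite index.
\end{lemma}

\begin{proof}
Choose an exact sequence $\Z G^m\xrightarrow{\partial}\Z G^a\to\Z G\to\Z\to0$.
Let $\ell\geq1$ bound the sum of the absolute values of the integer coefficients of $\partial(e)$, for each basis element $e$ of $\Z G^m$.
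If $[G:H]=n$ then $H/H'$ embeds in the cokernel of $\Z\otimes_{\Z H}\partial$.
This map is given by an integer matrix with $mn$ columns, each of Euclidean length at most $\ell$.
If the matrix has rank $r$, then the order of the torsion subgroup of its cokernel is the greatest common divisor of its $r\times r$ minors.
By Hadamard's inequality this is at most $\ell^r\leq\ell^{mn}$.
\end{proof}

If $V$ is a finite-dimensional $K$-vector space on which a finitely generated pro-$p$ group $P$ acts linearly and continuously, let $Z^1(P,V)$ be the space of cocycles.
These are the functions $c:P\to V$ with $c(gh)=c(g)+gc(h)$.
A cocycle is determined by its values on a set of generators, and so $z(V)=\dim_KZ^1(P,V)$ is finite.
The second lemma uses a standard tensor product argument to show that $z(V)/\dim V$ is smallest for regular representations.

\begin{lemma}
\label{regular}
Let $U$ be an open normal subgroup of $P$ which acts trivially on $V\neq0$. Then
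\[
\frac{d(U)-1}{[P:U]}\leq\frac{z(V)}{\dim_KV}-1.
\]
\end{lemma}

\begin{proof}
Let $n=[P:U]$ and $M=K[P/U]$.
By Shapiro's Lemma, $H^1(P;M)\cong\mathrm{Hom}(U,K)$ has dimension $d(U)$.
The space of coboundaries is isomorphic to $M/M^P$, which has dimension $n-1$.
Hence $z(M)=d(U)-1+n$.

Let $P$ act diagonally on $V\otimes_KM$.
Since $U$ acts trivially on $V$, this is a free $K[P/U]$-module of rank $\dim_KV$, and so $z(V\otimes M)=z(M)\dim_KV$.
Since $P/U$ is a $p$-group, $M$ has a filtration with $n$ factors, each isomorphic to the trivial module $K$.
Hence $V\otimes M$ has a filtration with $n$ factors isomorphic to $V$.
The functor $Z^1(P,-)$ is left exact, and so $z(V\otimes M)\leq nz(V)$.
Thus $(d(U)-1+n)\dim_KV\leq nz(V)$, which is the assertion.
\end{proof}

The third lemma is a form of the dimension theorem of algebraic geometry.

\begin{lemma}
\label{incidence}
Let $X$ and $Y$ be finite-dimensional $K$-vector spaces.
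For $u\in X$ let $J(u):Y\to K^r$ be a linear map whose matrix entries are polynomial functions of $u$, and suppose that $\dim\mathrm{Ker}\,J(u)\geq z$ for all $u$.
Let $f_1,\dots,f_s$ be linear forms on $X\times Y$.
Then the algebraic set
\[
Z=\{(u,c)\in X\times Y\mid J(u)c=0,\ f_1(u,c)=\dots=f_s(u,c)=0\}
\]
has dimension at least $\dim X+z-s$.
\end{lemma}

\begin{proof}
The set $O$ on which $J(u)$ has maximal rank is Zariski open and dense in $X$.
The set of pairs $(u,c)$ with $u\in O$ and $J(u)c=0$ is a vector bundle over $O$, of rank at least $z$.
Its closure $B$ in $X\times Y$ is therefore irreducible, of dimension at least $\dim X+z$, and $J(u)c=0$ on $B$.
Since $B$ contains $O\times\{0\}$ it contains $X\times\{0\}$, and hence the origin.
Thus the set of common zeros of $f_1,\dots,f_s$ on $B$ is not empty.
By Krull's height theorem it has dimension at least $\dim B-s$, and it is contained in $Z$.
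\end{proof}

\section{Schreier's inequality and Theorem B}
\label{schreier}

In this section we construct a module with few cocycles, to which Lemma \ref{regular} can be applied.

Let $P$ be a finitely generated pro-$p$ group and let $d=d(P)$.
Choose elements $x_1,\dots,x_d$ whose images generate the summands in a decomposition of $P/P'$ into procyclic groups.
These elements generate $P$.
Let $q_i\in\{p,p^2,\dots,\infty\}$ be the order of the image of $x_i$ in $P/P'$.

For $n\geq2$ let $R_n=K[y]/(y^n)$, and let $W_n=1+yR_n$.
This is a multiplicative abelian group whose exponent is a power of $p$.
We identify a homomorphism $\chi:P\to W_n$ with the vector
\[
u=(\chi(x_1)-1,\dots,\chi(x_d)-1)\in(yR_n)^d,
\]
and we let $X_n\subseteq(yR_n)^d$ be the set of all such vectors.
The trivial homomorphism corresponds to $u=0$.

\begin{lemma}
\label{jump}
The set $X_n$ is a $K$-linear subspace of $(yR_n)^d$. If $q=p^k$ with $k\geq1$ then
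\[
\dim X_{q+1}=\dim X_q+d-t_k(P).
\]
\end{lemma}

\begin{proof}
Since $W_n$ is an abelian $p$-group, $(u_1,\dots,u_d)$ lies in $X_n$ if and only if $(1+u_i)^{q_i}=1$ whenever $q_i$ is finite.
In characteristic $p$ this says that $u_i^{q_i}=0$.
Let $m_i(n)=\lceil n/q_i\rceil$ if $q_i$ is finite, and $m_i(n)=1$ otherwise.
Then
\[
X_n=\bigoplus_{i=1}^dy^{m_i(n)}R_n
\qquad\text{and}\qquad
\dim X_n=\sum_{i=1}^d(n-m_i(n)).
\]
If $q_i\leq q$ then $q_i$ divides $q$, and so $m_i(q+1)=m_i(q)+1$.
If $q_i>q$ then $m_i(q+1)=m_i(q)=1$.
The first case occurs for exactly $t_k(P)$ values of $i$.
\end{proof}

For $\chi\in X_q$ let $V_\chi$ be the $q$-dimensional vector space $R_q$, with $g\in P$ acting as multiplication by $\chi(g)$.
The idea of the next proof is that if all the modules $V_\chi$ had many cocycles, then we could use these to make more characters with values in $W_{q+1}$ than Lemma \ref{jump} allows.

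\begin{proposition}
\label{few}
Let $q=p^k$, with $k\geq1$.
There is a $\chi\in X_q$ such that $z(V_\chi)\leq dq-t_k(P)$.
\end{proposition}

\begin{proof}
Let $z$ be the least value of $z(V_\chi)$ for $\chi\in X_q$.
We identify a cocycle $c\in Z^1(P,V_\chi)$ with the vector $(c(x_1),\dots,c(x_d))$ in $Y=R_q^d$.

We show first that $Z^1(P,V_\chi)$ is the kernel of a matrix which depends polynomially on $\chi$.
Let $F$ be the free pro-$p$ group on $x_1,\dots,x_d$, and let $N$ be the kernel of the natural map $F\to P$.
The group $E=R_q\rtimes W_q$ of affine transformations of $R_q$ is a group of unitriangular matrices of size $q+1$ over $K$.
It is therefore nilpotent of class at most $q$, and its exponent divides $pq$.
Hence all homomorphisms $F\to E$ factor through one finite quotient $\overline{F}$ of $F$.
A pair $(\chi,(c_1,\dots,c_d))\in X_q\times Y$ determines such a homomorphism, by $x_i\mapsto(c_i,\chi(x_i))$.
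Its second coordinate is trivial on $N$, and $(c_1,\dots,c_d)$ lies in $Z^1(P,V_\chi)$ if and only if its first coordinate vanishes on $N$.
As $\overline{F}$ is finite, each of the finitely many elements in the image of $N$ is represented by a word $x_{i_1}\cdots x_{i_l}$ without inverses.
The first coordinate of the image of this word in $E$ is
\[
\sum_{a=1}^l\chi(x_{i_1})\cdots\chi(x_{i_{a-1}})\,c_{i_a}.
\]
The coefficients of $1,y,\dots,y^{q-1}$ in this sum are linear in $(c_1,\dots,c_d)$ and polynomial in the coordinates $u$ of $\chi$.
Taken together they form a matrix $J(u)$ with kernel $Z^1(P,V_\chi)$.

Now impose the further equations
\begin{equation}
\label{diagonal}
yc_i=u_i\quad\text{in }R_q,\qquad 1\leq i\leq d.
\end{equation}
Both sides lie in $yR_q$, which has dimension $q-1$.
Thus (\ref{diagonal}) amounts to the vanishing of $d(q-1)$ linear forms on $X_q\times Y$.
Let $Z$ be the set of pairs $(\chi,c)$ with $\chi\in X_q$ and $c\in Z^1(P,V_\chi)$ which satisfy (\ref{diagonal}).
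By Lemma \ref{incidence},
\begin{equation}
\label{lower}
\dim Z\geq\dim X_q+z-d(q-1).
\end{equation}

Let $(\chi,c)\in Z$.
The functions $g\mapsto yc(g)$ and $g\mapsto\chi(g)-1$ are cocycles with values in $V_\chi$.
They agree on the generators, and so they are equal.
Multiplication by $y$ defines an isomorphism of $K[y]$-modules $\mu:R_q\to yR_{q+1}$.
Define $\psi:P\to W_{q+1}$ by $\psi(g)=1+\mu(c(g))$.
The reduction of $\psi(g)$ modulo $y^q$ is $1+yc(g)=\chi(g)$.
Hence $\psi(g)\mu(v)=\mu(\chi(g)v)$ for all $v\in R_q$, and so
\[
\psi(g)\psi(h)=\psi(g)+\psi(g)\mu(c(h))=1+\mu\bigl(c(g)+\chi(g)c(h)\bigr)=\psi(gh).
\]
Thus $\psi\in X_{q+1}$.
The map $(\chi,c)\mapsto\psi$ is given in coordinates by $(u,c)\mapsto(\mu(c_1),\dots,\mu(c_d))$, and so it is a morphism from $Z$ to $X_{q+1}$.
It is injective, since $\psi$ determines both $c$ and $\chi$.
By Lemma \ref{jump},
\begin{equation}
\label{upper}
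\dim Z\leq\dim X_{q+1}=\dim X_q+d-t_k(P).
\end{equation}
Comparing (\ref{lower}) with (\ref{upper}) gives $z\leq dq-t_k(P)$.
\end{proof}

We can now prove Theorem B.

\begin{theorem}
\label{thmB}
Let $P$ be a finitely generated pro-$p$ group, let $k\geq1$, and let $U$ be an open normal subgroup contained in $P'P^{p^k}$. Then
\[
\RG(P)\leq\frac{d(U)-1}{[P:U]}\leq d(P)-1-\frac{t_k(P)}{p^k}.
\]
\end{theorem}

\begin{proof}
Let $q=p^k$, and let $\chi$ be as in Proposition \ref{few}.
The group $W_q$ is abelian of exponent $q$, and so $U$ acts trivially on $V_\chi$.
Since $\dim_KV_\chi=q$, the second inequality follows from Lemma \ref{regular}.
The first is immediate from the definition of $\RG(P)$.
\end{proof}

Such subgroups $U$ always exist, since $P'P^{p^k}$ is open.
If $P$ is the free pro-$p$ product of $t$ copies of $\Z/p^k\Z$ and $d-t$ copies of $\Z_p$, then $U$ is a free pro-$p$ group of rank $1+[P:U](d-1-t/p^k)$, by the Kurosh subgroup theorem for open subgroups.
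Thus the factor $1/p^k$ cannot be improved.

\section{pro-$p$ completions of groups of type $FP_2$}
\label{main}

When $U$ is small the ratio $(d(U)-1)/[P:U]$ is already close to its infimum.
Theorem \ref{thmB}, applied to $U$, then leaves little room for summands of bounded order in $U/U'$.

\begin{theorem}
\label{prop}
Let $P$ be a finitely generated pro-$p$ group, and let $U$ run through the directed set of its open normal subgroups. Then
\begin{enumerate}
\item $\lim_Ut_k(U)/[P:U]=0$, for every $k\geq1$;
\item if there is a constant $c\geq1$ such that $|T(U)|\leq c^{[P:U]}$ for all $U$, then $\lim_Ut(U)/[P:U]=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let
\[
\delta(U)=\frac{d(U)-1}{[P:U]}-\RG(P),
\]
so that $\delta(U)\geq0$ and $\lim_U\delta(U)=0$.
By (\ref{mult}) and Theorem \ref{thmB} for the group $U$,
\[
[P:U]\,\RG(P)=\RG(U)\leq d(U)-1-\frac{t_k(U)}{p^k}.
\]
Hence $t_k(U)/[P:U]\leq p^k\delta(U)$, which proves (1).
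Under the hypothesis of (2), this and (\ref{large}) give
\[
\frac{t(U)}{[P:U]}\leq p^k\delta(U)+\frac{\log_pc}{k}.
\]
Thus $\limsup_Ut(U)/[P:U]\leq(\log_pc)/k$.
Since $k$ is arbitrary, the limit is 0.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $P=\widehat{G}_p$, and let $U_j$ be the closure of the image of $G_j$.
The $U_j$ are cofinal among the open normal subgroups of $P$.
By Lemma \ref{hadamard}, the hypothesis of Theorem \ref{prop}(2) holds for $P$.
Hence $t(U_j)/[P:U_j]\to0$, and by (\ref{dictionary}) this is the first assertion.

If $G$ is infinite and residually-$p$ then $\bigcap G_j=1$ and $[G:G_j]\to\infty$.
Applying Theorem \ref{luck} to a finitely generated partial free resolution of $\Z$ of length 2, we obtain
\[
\RG(\widehat{G}_p)=\lim_{j\to\infty}\frac{\beta_1(G_j;\F_p)}{[G:G_j]}
=\lim_{j\to\infty}\frac{\beta_1(G_j;\Q)}{[G:G_j]}=\beta_1^{(2)}(G).\qedhere
\]
\end{proof}

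The first assertion of Theorem A has no residual hypothesis, and so it can be applied inside any subgroup of finite index.

\begin{corollary}
\label{resfin}
Let $G$ be a residually finite group of type $FP_2$, and let $p$ be any prime.
There is a chain $(G_j)$ which defines the profinite topology of $G$ and for which
\[
\lim_{j\to\infty}\frac{\beta_1(G_j;\F_p)}{[G:G_j]}=\beta_1^{(2)}(G).
\]
No chain with trivial intersection gives a smaller lower limit.
\end{corollary}

\begin{proof}
Let $H_1,H_2,\dots$ list the normal subgroups of finite index in $G$, with repetitions allowed, and let $G_0=G$.
Given $G_{j-1}$, let $H=G_{j-1}\cap H_j$.
This group is of type $FP_2$.
Its derived $p$-series, given by $D_0=H$ and $D_{i+1}=D_i'D_i^p$, defines its pro-$p$ topology.
Each $D_i$ is characteristic in $H$, and so is normal in $G$.
By Theorem A for $H$, we may take $G_j$ to be a term of this series with
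\[
\beta_1(G_j;\F_p)-\beta_1(G_j;\Q)\leq[H:G_j]/j\leq[G:G_j]/j.
\]
The first assertion now follows from Theorem \ref{luck}.
So does the second, since $\beta_1(-;\F_p)\geq\beta_1(-;\Q)$ for finitely generated groups.
\end{proof}

\section{$PD_n$-groups with $n\leq4$}
\label{PD}

In these dimensions duality reduces the comparison of Betti numbers to degree 1.

\begin{proof}[Proof of Theorem C]
Fix $j$, and let $e_i=\beta_i(X_j;\F_p)-\beta_i(X_j;\Q)$.
Then $e_0=0$ and $e_1=\beta_1(G_j;\F_p)-\beta_1(G_j;\Q)$.
Poincar\'e duality gives $e_i=e_{n-i}$.
The Euler characteristic does not depend on the field, and so $e_2=2e_1$ if $n=4$.
Hence $0\leq e_i\leq2e_1$ for all $i$, whenever $n\leq4$.
By Theorem A, $e_i/[G:G_j]\to0$ as $j\to\infty$.
The chain complex of $\widetilde{X}$ is homotopy equivalent to a complex of finitely generated free $\Z G$-modules, and so the result follows from Theorem \ref{luck}.
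\end{proof}

If $G$ is only residually finite, the same proof gives the conclusion of Theorem C for the chain constructed in Corollary \ref{resfin}.

\begin{corollary}
\label{PD3}
Let $G$ be an orientable $PD_3$-group which is residually-$p$ and has $\beta_1^{(2)}(G)=0$.
Then $\widehat{G}_p$ is an orientable pro-$p$ $PD_3$-group of rank gradient $0$.
\end{corollary}

\begin{proof}
Theorem A gives $\RG(\widehat{G}_p)=0$.
It remains to exclude types (a), (c) and (d) of Theorem \ref{four}.
If $V\leq U$ are open subgroups of $\widehat{G}_p$ then
\[
d(V)-1\geq\mathrm{def}(V)-1\geq[U:V](\mathrm{def}(U)-1),
\]
by the Reidemeister--Schreier process.
Hence groups of type (c) have positive rank gradient.
Since $G$ embeds in $\widehat{G}_p$, type (a) is impossible.
In type (d) the group $G$ would be virtually abelian, and hence virtually cyclic, since its completion is virtually $\Z_p$.
This is impossible for a $PD_3$-group.
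\end{proof}

The new assertion here is the vanishing of the rank gradient, since type (c) can also be excluded directly by Theorem \ref{luck}.
The hypothesis $\beta_1^{(2)}(G)=0$ holds for the groups of all closed orientable aspherical 3-manifolds, by the computation of Lott and L\"uck \cite{LL} together with the Geometrization Theorem.

\begin{corollary}
\label{PD4}
Let $G$ be an orientable $PD_4$-group which is residually-$p$ and has $\beta_1^{(2)}(G)=0$, and let $(G_j)$ be a chain which defines its pro-$p$ topology.
Then $\beta_i(G_j;\F_p)/[G:G_j]$ tends to $\chi(G)$ if $i=2$, and to $0$ otherwise.
If $\widehat{G}_p$ is a pro-$p$ $PD_4$-group then $\chi(\widehat{G}_p)\geq0$.
\end{corollary}

\begin{proof}
For $i\neq2$ the first assertion follows from Theorem A and duality.
For $i=2$ it then follows from the equation $\chi(G_j)=[G:G_j]\chi(G)$.
If $P=\widehat{G}_p$ is a pro-$p$ $PD_4$-group and $U$ is open in $P$, then
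\[
[P:U]\chi(P)=\chi(U)=2-2d(U)+\beta_2(U;\F_p)\geq-2(d(U)-1).
\]
Hence $\chi(P)\geq-2\RG(P)=0$.
\end{proof}

According to the recent preprint \cite{OAI}, the hypothesis $\beta_1^{(2)}(G)=0$ holds whenever $G$ is the group of a finite aspherical $PD_4$-complex.
None of our proofs uses that result.

\section{Class field towers}
\label{towers}

For number fields, Minkowski's bound takes the place of Lemma \ref{hadamard}.

\begin{proof}[Proof of Theorem D]
Let $P$ be the Galois group of $\bigcup L_m$ over $L$, and let $P_m$ be the subgroup fixing $L_m$.
Then $P_{m+1}=P_m'$.
By class field theory, $P_m/P_m'$ is isomorphic to the Sylow $p$-subgroup of $Cl(L_m)$.
In particular $P$ is finitely generated, and
\[
t(P_m)=d(P_m)=\dim_{\F_p}Cl(L_m)/pCl(L_m).
\]
Write $n_m=[L_m:L]=[P:P_m]$.

Let $M$ be a number field with discriminant $D_M$.
Every ideal class of $M$ contains an integral ideal of norm at most $|D_M|^{1/2}$, and the number of integral ideals of norm at most $x$ is at most $x^2\zeta_M(2)$.
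Hence
\[
|Cl(M)|\leq|D_M|\,\zeta_M(2)\leq|D_M|\,\zeta(2)^{[M:\Q]}.
\]
Since $L_m/L$ is unramified, $|D_{L_m}|=|D_L|^{n_m}$.
Thus there is a constant $a>0$ such that $\log_p|T(P_m)|\leq an_m$ for all $m$.

Let $\rho_m=(d(P_m)-1)/n_m$.
This is non-negative, since the tower is infinite.
By (\ref{large}), $t_k(P_m)/n_m\geq\rho_m-a/k$ for every $k\geq1$.
Applying Theorem \ref{thmB} to the open subgroup $P_{m+1}$ of $P_m$, and dividing by $n_m$, gives
\[
\rho_{m+1}\leq\rho_m-p^{-k}(\rho_m-a/k).
\]
Equivalently, $\rho_{m+1}-a/k\leq(1-p^{-k})(\rho_m-a/k)$.
By induction on $m$,
\[
\rho_m\leq\frac ak+(1-p^{-k})^m\rho_0\qquad\text{for all }k\geq1.
\]
For $m\geq p^2$ take $k=\lfloor\frac12\log_pm\rfloor$.
Then $(1-p^{-k})^m\leq e^{-\sqrt m}$, and so $\rho_m=O(1/\log m)$.
Finally $d(P_m)/n_m=\rho_m+1/n_m$, and $n_m\geq p^m$.
\end{proof}

\section{Examples and dimension drop}
\label{examples}

We first comment on the hypotheses of Theorem A.
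Osin \cite{Os} and Schlage-Puchta \cite{SP} constructed finitely generated torsion groups with positive $p$-gradient.
All their subgroups have trivial rational homology in degree 1.
Thus the condition $FP_2$ cannot be weakened to finite generation in the first assertion of Theorem A, and the bound on $|T(U)|$ cannot be omitted from Theorem \ref{prop}(2).
We do not know whether it can be omitted when $P$ is finitely presented as a pro-$p$ group.

Let $G$ be the right-angled Artin group of a finite flag complex $\Delta$.
Avramidi, Okun and Schreve \cite{AOS} showed that $\beta_i(G_j;F)/[G:G_j]$ tends to the reduced Betti number $\widetilde{\beta}_{i-1}(\Delta;F)$, for every field $F$ and every chain with trivial intersection.
These groups are residually-$p$.
Taking $H_1(\Delta;\Z)\cong\Z/p\Z$ shows that Theorem A does not extend to degree 2.

We now prove Theorem E.
Its case $Q=1$ gives $PD_4$-groups with $\beta_1^{(2)}(G)=0$ and $\RG(\widehat{G}_p)=-\chi(C)>0$, so a residual hypothesis is needed in Theorem C.
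The device of making relators simple by adding handles is familiar from the construction of Lefschetz fibrations with given fundamental group \cite{ABKP}.

\begin{lemma}
\label{tori}
Let $Q$ be a finitely presented group.
There is a based closed orientable surface $S$ of genus at least $2$, with subsurfaces $T_1,\dots,T_m$ missing the base point, such that $m\geq2$, each $T_i$ is a torus with one boundary component, and the quotient of $\pi_1(S)$ by the normal closure of the images of the $\pi_1(T_i)$ is isomorphic to $Q$.
(The $T_i$ need not be disjoint.)
\end{lemma}

\begin{proof}
Choose a closed orientable surface $S_0$ of genus at least 2 and an epimorphism $\pi_1(S_0)\to Q$.
Its kernel is normally generated by a nonempty finite family of immersed closed curves in general position.
At each self-crossing of one of these curves, replace a small disc by a torus with one boundary component, and let one of the two strands run over the new handle.
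Insert one further handle in the same way at an ordinary point of each curve, and let the curve run over it.
Call the resulting surface $S$.
Each curve has become a simple closed curve $\alpha$, which meets the belt circle $\beta$ of its further handle transversely in one point.
A thin regular neighbourhood of $\alpha\cup\beta$ is a torus with one boundary component.

Let the $T_i$ be these neighbourhoods together with all the inserted tori, and choose a base point outside them.
Killing the fundamental groups of the inserted tori gives back $\pi_1(S_0)$.
There each $\beta$ becomes trivial and each $\alpha$ becomes the original curve.
Killing the remaining $\pi_1(T_i)$ therefore gives $Q$.
\end{proof}

\begin{proof}[Proof of Theorem E]
Let $S$ and $T_1,\dots,T_m$ be as in Lemma \ref{tori}, and let $A=\pi_1(S)$.
Let $\phi_i$ be an orientation-preserving diffeomorphism of $S$ which is supported in $T_i$ and acts on $H_1(T_i;\Z)\cong\Z^2$ by the matrix
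$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.
Then $\phi_i-1$ is an automorphism of $H_1(T_i;\Z)$.
Let $C$ be the orientable surface group of genus $m$.
It maps onto a free group of rank $m$, and we let it act on $S$ through this quotient, with the free generators acting as $\phi_1,\dots,\phi_m$.
Then $G=A\rtimes C$ is the fundamental group of an orientable bundle with fibre $S$ over a closed orientable surface of genus $m$.
Hence $G$ is an orientable $PD_4$-group.

The map $\phi_i$ induces the identity on $S/T_i$, and the epimorphism $A\to Q$ factors through $\pi_1(S/T_i)$.
Hence $A\to Q$ is $C$-invariant, and it extends to an epimorphism $f:G\to Q\times C$.

Join the base point to $\partial T_i$ by an arc which meets $T_i$ only at its end, and let $A_i\leq A$ be the corresponding image of $\pi_1(T_i)$.
The kernel of $f$ is the normal closure of the $A_i$.
The map $\phi_i$ fixes the arc, and so preserves $A_i$.
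Since $\phi_i-1$ is onto on $H_1(T_i;\Z)$, every element of $A_i$ is congruent modulo $A_i'$ to $\phi_i(a)a^{-1}$ for some $a\in A_i$.
As $\phi_i$ is induced by conjugation in $G$, it follows that $A_i\leq[G,A_i]$.
Therefore $A_i$ lies in every term of the lower central series of $G$.
Thus every homomorphism from $G$ to a finite $p$-group factors through $f$, and so $\widehat{G}_p\cong\widehat{Q}_p\times\widehat{C}_p$.
\end{proof}

Recall that $G$ is \emph{$p$-good} if $H^*(\widehat{G}_p;M)\to H^*(G;M)$ is an isomorphism for every finite $p$-primary $\widehat{G}_p$-module $M$.

\begin{corollary}
For each $n\geq4$ there are closed orientable aspherical $n$-manifolds with fundamental groups $G$ and $H$ such that, for all primes $p$,
\begin{enumerate}
\item $\widehat{G}_p$ is an orientable pro-$p$ $PD_{n-1}$-group;
\item $\widehat{H}_p$ is an orientable pro-$p$ $PD_n$-group, but $H$ is not $p$-good.
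\end{enumerate}
\end{corollary}

\begin{proof}
Suppose first that $n=4$.
Let $G$ and $H$ be the groups given by Theorem E for $Q=\Z$ and $Q=\Z^2$, respectively.
The completion of an orientable surface group is an orientable pro-$p$ $PD_2$-group, and so $\widehat{G}_p$ and $\widehat{H}_p$ are orientable pro-$p$ Poincar\'e duality groups of dimensions 3 and 4.
We have $\chi(\widehat{H}_p)=0$, whereas $\chi(H)=\chi(A)\chi(C)>0$.
Since $\beta_1(H;\F_p)=\beta_1(\widehat{H}_p;\F_p)$, duality gives
\[
\beta_2(H;\F_p)-\beta_2(\widehat{H}_p;\F_p)=\chi(H)>0.
\]
Thus $H$ is not $p$-good.
For $n>4$ take products with the torus of dimension $n-4$.
By the K\"unneth formula, the difference of the second Betti numbers is unchanged.
\end{proof}

\end{document}
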